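\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Horocycle rigidity for Painlev\'e VI]{Horocycle rigidity and poles for
the unitary solutions of Painlev\'e VI equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hitchin's formula identifies the unitary solutions of one special Painlev\'e VI
equation with points of a real torus on which the modular group acts linearly,
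so that Ratner's theory applies to them. For general parameters the action is
nonlinear. In this paper, we prove for all non-resonant parameters that every
transcendental solution with unitary monodromy becomes equidistributed among all
unitary solutions as $\im\tau\to0$. We also classify the invariant measures of
the horocycle flow in all the nonlinear cases. As an application, we compute the
mean number of poles per branch of every such solution, and show that the poles
are dense among the flat tori on which the associated mean field equation has an
even solution. The main tool is a large sieve inequality coming from a
holomorphic motion.
\end{abstract}
\maketitle

\section{Introduction}

A transcendental solution of Painlev\'e VI has infinitely many branches, and it
is natural to ask how they are distributed. We answer this question for the
solutions with unitary monodromy, which are those that arise from mean field
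equations on flat tori.

\subsection{The elliptic form and Hitchin's solutions}

For $\tau$ in the upper half plane $\HH$, let $E_\tau=\CC/(\ZZ+\tau\ZZ)$,
$(\omega_0,\dots,\omega_3)=(0,1,\tau,1+\tau)$ and $e_k=\wp(\omega_k/2|\tau)$. The
substitution
\[
t=\frac{e_3-e_1}{e_2-e_1},\qquad \lambda=\frac{\wp(p|\tau)-e_1}{e_2-e_1}
\]
brings Painlev\'e VI for $\lambda(t)$ to its elliptic form \cite{Manin}
\begin{equation}\label{PVI}
\frac{d^2p}{d\tau^2}=\frac{-1}{8\pi^2}\sum_{k=0}^3\theta_k^2\,
\wp'\Big(p+\frac{\omega_k}{2}\Big|\tau\Big),\qquad \theta_k=n_k+\tfrac12 .
\end{equation}
We always assume that $\theta_k\in\RR\setminus\ZZ$. The function $\lambda$ is
meromorphic in $\tau\in\HH$, and $t:\HH\to\CC\setminus\{0,1\}$ is the universal
covering, with group $\Gamma=\Gamma(2)/\pm1$. Let $\cF$ be the fundamental domain
$\{|\re\tau|<1,\ |\tau\pm\frac12|>\frac12\}$ with half of its boundary. The
\emph{branches} of $\lambda(t)$ are its restrictions to the tiles $\gamma\cF$.

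When all $n_k=0$, Hitchin \cite{Hitchin} found the solutions
\begin{equation}\label{Hit}
\wp(p)=\wp(a+b\tau)+\frac{\wp'(a+b\tau)}{2(\zeta(a+b\tau)-a\eta_1-b\eta_2)} .
\end{equation}
A change of branch acts linearly on $(a,b)$. For real $(a,b)$, the distribution
of the branches is therefore a problem about affine lattices, which is solved by
Ratner's theorem \cite{Ratner} and the work of Elkies and McMullen \cite{EM}.
This applies whenever all $n_k\in\ZZ$. For the other parameters the action is
nonlinear and no formula like \eqref{Hit} is available.

\subsection{Unitary monodromy and the mean field equation}

Chen, Kuo and Lin \cite{CKL} showed that \eqref{PVI} is the isomonodromic
equation of a generalized Lam\'e equation on $E_\tau$ with apparent singularities
at $\pm p$. In the variable $\xi=(\wp(z)-e_1)/(e_2-e_1)$, and after a gauge
transformation, this is a Fuchsian equation with Riemann scheme
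\begin{equation}\label{scheme}
\begin{pmatrix}
t_0=\infty&t_1=0&t_2=1&t_3=t&\lambda\\
(1-\theta_0)/2&-\theta_1/2&-\theta_2/2&-\theta_3/2&0\\
(1+\theta_0)/2&\theta_1/2&\theta_2/2&\theta_3/2&2
\end{pmatrix}.
\end{equation}
We call $p(\tau)$ \emph{unitary} if the monodromy group of \eqref{scheme} is
conjugate into $SU(2)$. For $n_k>-\frac12$ this means that the linear equation
comes from an even solution of
\[
\Delta u+e^u=8\pi\sum_{k=0}^3n_k\delta_{\omega_k/2}+4\pi(\delta_p+\delta_{-p})
\quad\text{in }E_\tau,
\]
which is the problem that motivated \cite{CKL}. Unitary monodromy is
automatically irreducible. Otherwise it would be diagonal in some basis
$y_1,y_2$, and $d\log(y_1/y_2)$ would be a rational form with at least four poles
and at most one zero.

At a pole $\tau_0$ of $\lambda$ we have
$p(\tau)^2\sim\pm\frac{i\theta_0}{\pi}(\tau-\tau_0)$. We denote the two sets of
poles by $P^+$ and $P^-$. By \cite[Theorem 1.5]{CKL}, at a point of $P^\pm$ the
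apparent singularity disappears, and \eqref{scheme} tends to a Heun equation with
exponent differences
\[
\theta^\pm=(\theta_0\pm1,\theta_1,\theta_2,\theta_3).
\]
If these four numbers are positive, each such pole of a unitary solution thus
gives an even solution of
\begin{equation}\label{MFE}
\Delta u+e^u=8\pi(n_0\pm1)\delta_0+8\pi\sum_{k=1}^3n_k\delta_{\omega_k/2}
\quad\text{in }E_\tau .
\end{equation}

Let $\vartheta$ be $\theta^+$ or $\theta^-$. For either choice, the monodromy of
a unitary solution is a point of
\[
S=\{(M_k)\in SU(2)^4:\ M_0M_1M_2M_3=I,\ \tr M_k=2\cos\pi\vartheta_k\}/SU(2).
\]
Conversely, every point of the set $S^*$ of irreducible classes comes from a
solution \cite{IIS}. We assume $S^*\neq\emptyset$. Then $S$ is a sphere, and
$\Gamma$ acts on it in such a way that $(\tau,x)$ and $(\gamma\tau,\gamma x)$
define the same local system. The action preserves the normalized symplectic area
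$\mu$. A solution is algebraic if and only if its orbit is finite \cite{Iwasaki}.

\subsection{Equidistribution, invariant measures and poles}

Let $G=PSL(2,\RR)$ and
\[
\cX=\Gamma\backslash(G\times S),\qquad
u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
a_s=\begin{pmatrix}e^{-s/2}&0\\0&e^{s/2}\end{pmatrix}.
\]
The group $G$ acts on $\cX$ on the right and preserves the probability measure
$m$ obtained from Haar measure and $\mu$. The $G$-orbit of $(1,x)$ is the unit
tangent bundle of the Riemann surface of the solution with monodromy $x$. Note
that $u_ra_s\cdot i=r+ie^{-s}$. We write $\|\gamma\|$ for the Euclidean norm of a
matrix.

\begin{theorem}\label{T1}
Let $x\in S$ be the monodromy of any transcendental unitary solution of
\eqref{PVI}. Then for all $g\in G$ and $\Phi\in C_c(\cX)$,
\begin{equation}\label{equi}
\lim_{s\to\infty}\int_0^1\Phi(gu_ra_s,x)\,dr=\int_\cX\Phi\,dm .
\end{equation}
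Moreover, the points $\gamma x$ with $\gamma\in\Gamma$, $\|\gamma\|\le T$, become
equidistributed with respect to $\mu$ as $T\to\infty$.
\end{theorem}

There is no Diophantine condition on $x$, and no averaging in $s$ or $T$. Our
second result is the analogue of Ratner's measure classification.

\begin{theorem}\label{T2}
Suppose that the $n_k$ are not all integers. Let $\nu$ be an ergodic invariant
probability measure of the horocycle flow $(u_r)$ on $\cX$. Then one of the
following holds.
\begin{itemize}
\item[(i)] $\nu=m$.
\item[(ii)] $\nu$ is the $G$-invariant measure on
$\Gamma\backslash(G\times\Gamma x)$ for a finite orbit $\Gamma x$.
\item[(iii)] $\nu$ lies over a closed horocycle of $\Gamma\backslash G$. It is
then the uniform measure on a periodic orbit, or on a two-dimensional torus on
which the flow is linear.
\end{itemize}
\end{theorem}

\begin{remark}
The exception is necessary. If all $n_k\in\ZZ$, then $S=(\RR^2/\ZZ^2)/\pm1$, and
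for each $c\ne0$ the section $x=\pm c\,g\binom10$ carries a further invariant
measure. Thus the nonlinear equations are more rigid than Hitchin's.
\end{remark}

To count poles, define $\bar\vartheta_k\in(0,1)$ by
$\cos\pi\bar\vartheta_k=\cos\pi\vartheta_k$. For $\{j,k,l\}=\{1,2,3\}$ put
\[
J_j=J(\bar\vartheta_0,\bar\vartheta_j)\cap J(\bar\vartheta_k,\bar\vartheta_l),
\qquad J(a,b)=\big[\,|a-b|,\ \min(a+b,2-a-b)\,\big],
\]
and let
\begin{equation}\label{kappa}
\kappa(\vartheta)=\frac14\Big(\sum_{k=0}^3\vartheta_k^2-
\sum_{j=1}^3\frac1{|J_j|}\int_{J_j}\sigma^2d\sigma\Big).
\end{equation}

\begin{theorem}\label{T3}
There are absolutely continuous measures $\nu^\pm$ on $\CC\setminus\{0,1\}$, of
mass $\kappa(\theta^\pm)$, such that every transcendental unitary solution of
\eqref{PVI} has the following properties.
\begin{itemize}
\item[(i)] The numbers $\#(P^\pm\cap\gamma\cF)$ are bounded, and their mean over
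$\|\gamma\|\le T$ tends to $\kappa(\theta^\pm)$ as $T\to\infty$.
\item[(ii)] For each bounded interval $I$ and each
$\varphi\in C_c(\CC\setminus\{0,1\})$,
\[
\lim_{y\to0}\ y\sum_{\tau\in P^\pm,\ \re\tau\in I,\ \im\tau\ge y}\varphi(t(\tau))
=\frac{|I|}{2\pi}\int\varphi\,d\nu^\pm .
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{C1}
For every transcendental unitary solution, the real axis is a natural boundary of
$\wp(p(\tau)|\tau)$. If all entries of $\theta^\pm$ are positive, then $t(P^\pm)$
is dense in the set of all $t(\tau)$ for which \eqref{MFE} has an even solution.
\end{corollary}

\begin{remark}
For the Lam\'e equation of real index $n$, with fractional part $\{n\}$,
\[
\kappa(n+\tfrac12,\tfrac12,\tfrac12,\tfrac12)
=\tfrac14\big(n(n+1)+\{n\}(1-\{n\})\big).
\]
For integer $n$, poles of algebraic solutions were counted in \cite{CKL2,CKL3},
in connection with the Dahmen--Beukers conjecture. Theorem \ref{T3} (i) is a
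transcendental counterpart of that count.
\end{remark}

Section 2 constructs two families of positive harmonic functions of $\tau$ from
the Mehta--Seshadri correspondence. In Section 3 one family gives a large sieve
inequality, and the other shows that nearby solutions separate. Together they
show that only boundedly many solutions can violate \eqref{equi} by a given
amount, and Theorem \ref{T1} follows. Theorem \ref{T2} is proved in Section 4,
and Theorem \ref{T3} in Section 5.

We end the introduction with a comparison with earlier work. Goldman
\cite{Goldman} proved that $\mu$ is ergodic, and Cantat and Loray \cite{CL}
proved that infinite orbits are dense in $S$. Flows of the above kind were
introduced by Forni and Goldman \cite{FG}. The closest results concern random
walks. Building on \cite{BRH}, Chung \cite{Chung} and Cantat, Dupont and
Martin-Baillon \cite{CDM} classified stationary measures on these surfaces.
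B\'enard and Zhang \cite{BZ} proved equidistribution without Ces\`aro averaging
for expanding random walks, and DeWitt and Dolgopyat \cite{DD} obtained spectral
gaps by a microlocal method, whose idea we use in Lemma \ref{mixing}. The
averages in Theorem \ref{T1}, which are the ones needed to count poles in the
$\tau$-plane, are not convolution powers. Their limits are a priori only
invariant under the horocycle flow, and we use no classification of stationary
measures. The use of harmonic functions along holomorphic motions is familiar
from \cite{Astala,FRY}, and the energy method of \cite{FS} suggested our sieve.
Lemma \ref{linear} is a drift inequality in the style of \cite{EMM}. We obtain no
rate of convergence, and we do not describe individual horocycle orbits.

\section{The monodromy surface and its holomorphic motion}

In this section, we collect the properties of $S$ that are needed later. The
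letters $c,C$ denote positive constants which may change from line to line.

\subsection{The action of $\Gamma$}

Essential simple closed curves on the four-punctured sphere are indexed, like the
cusps of $\Gamma$, by primitive vectors $\pm\alpha\in\ZZ^2$. Let $x_\alpha$ be
the trace along the curve $\alpha$, so that
$x_{\gamma\alpha}(\gamma x)=x_\alpha(x)$. On $S$ we write
$x_\alpha=2\cos\pi\sigma_\alpha$ with $\sigma_\alpha\in[0,1]$. Let $x_1,x_2,x_3$
be the traces along $(1,0),(0,1),(1,1)$, numbered so that the $j$th curve
encloses $t_0$ and $t_j$. Let $T_\alpha\in\Gamma$ be the twist
$w\mapsto w+2\det(\alpha,w)\alpha$. The following facts are known; see also
\cite[Sections 1--3]{CDM}.

\medskip\noindent\textbf{Theorem A.} \cite{BG,Goldman,CL,LT} {\itshape The
complex character variety is a cubic surface $X=\{f=0\}$, where
\[
f=x_1x_2x_3+x_1^2+x_2^2+x_3^2-b_1x_1-b_2x_2-b_3x_3-b_0 .
\]
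Its singular points are the reducible classes. The set $S\subset[-2,2]^3$ is a
topological sphere, the closure of a component of the smooth real locus.
\begin{itemize}
\item[(i)] $\Gamma$ acts by the even words in the involutions
$\iota_j:x_j\mapsto x_j-\partial_jf$. If $\det(\alpha,\beta)=\pm1$, then
\begin{equation}\label{edge}
x_{\alpha+\beta}+x_{\alpha-\beta}+x_\alpha x_\beta=b_j,
\end{equation}
where the $j$th curve is congruent to $\alpha+\beta$ modulo $2$.
\item[(ii)] $\Gamma$ preserves a multiple $\Omega$ of
$dx_1\wedge dx_2/\partial_3f$ with the following property. Away from the two
extreme levels of $\sigma_\alpha$, there is a coordinate
$\phi_\alpha\in\RR/\ZZ$ on $S$ such that
\[
\Omega=d\sigma_\alpha\wedge d\phi_\alpha,\qquad
T_\alpha(\sigma_\alpha,\phi_\alpha)=(\sigma_\alpha,\phi_\alpha\pm\sigma_\alpha).
\]
The extreme levels are fixed pointwise by $T_\alpha$. The range of $\sigma_j$ is
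$J_j$.
\item[(iii)] The probability measure $\mu$ proportional to $|\Omega|$ is ergodic.
\item[(iv)] $X$ is the Cayley cubic, $(b_0,b_1,b_2,b_3)=(4,0,0,0)$, exactly when
all $n_k\in\ZZ$. Otherwise $\Gamma$ has only finitely many finite orbits.
\end{itemize}}
\medskip

At a reducible point of $S$, write
$M_k=\operatorname{diag}(e^{i\varphi_k},e^{-i\varphi_k})$ with
$\sum\varphi_k=0$. The quadratic part of $f$ there is
\[
Q(v)=v_1^2+v_2^2+v_3^2+x_1v_2v_3+x_2v_1v_3+x_3v_1v_2,
\qquad x_j=2\cos(\varphi_0+\varphi_j),
\]
with Gram determinant $-4\prod\sin\varphi_k\ne0$. The form $Q$ is indefinite
because the point is not isolated, and it is positive semidefinite on the
coordinate planes. So its signature is $(2,1)$. By the analytic Morse lemma,
$(X,S)$ is locally $(\CC^2/\pm1,\RR^2/\pm1)$, and $\Omega$ lifts to an area form.
We call these points \emph{nodes}. They are fixed by each $\iota_j$.

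Thus $S$ is a compact analytic orbifold. Smoothness and tangent vectors are
understood in finitely many fixed orbifold charts. We fix a Riemannian metric
with area form $\Omega$, norm $\|\cdot\|$ and distance $d$.

\begin{lemma}\label{bounds}
Let $\gamma\in\Gamma$.
\begin{itemize}
\item[(i)] In charts, $\gamma$ is defined on every ball of radius
$c\|\gamma\|^{-2}$, and there $|D\gamma|\le C\|\gamma\|^2$ and
$|D^2\gamma|\le C\|\gamma\|^4$.
\item[(ii)] For $x\ne y$ there is a set $V\subset T_xS$ of at most two unit
vectors, independent of $\gamma$, such that $d(x,y)\le c\|\gamma\|^{-8}$ implies
\[
\min_{v\in V}\|D\gamma\,v\|\le C\Big(1+\frac{d(\gamma x,\gamma y)}{d(x,y)}\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\ell=\|\gamma\|$. By \eqref{edge} and induction, $x_{(a,b)}$ is a polynomial
of degree at most $|a|+|b|$. Hence $\gamma$ is a polynomial automorphism of
$\RR^3$ of degree at most $C\ell$, which preserves the solid $\mathcal B$ bounded
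by $S$. This solid is convex, since otherwise an open set of lines would meet the
cubic in four points. Markov's inequality for convex bodies gives
$|D^k\gamma|\le(C\ell^2)^k$ on $\mathcal B$ for $k\ge1$. By Taylor's formula,
$|D\gamma|\le C\ell^2$ on the complex $c\ell^{-2}$-neighborhood of $\mathcal B$.

Therefore $\gamma$ maps a complex chart ball of radius $c\ell^{-2}$ into the
range of a single chart. It lifts to that chart, because a punctured ball in
$\CC^2$ is simply connected. Cauchy's estimates give (i).

For (ii), let $w$ represent $x$ in a chart. Pull back a shortest path from
$\gamma x$ to $\gamma y$ by $\gamma^{-1}$, and lift it starting at $w$. The lift
has length at most $C\ell^4d(x,y)$ and ends at $w+v$, one of the at most two
representatives of $y$. So $c\,d(x,y)\le|v|\le C\ell^4d(x,y)$, and (i) gives
$|D\gamma\,v|\le Cd(\gamma x,\gamma y)+C\ell^4|v|^2$. Now divide by $|v|$.
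\end{proof}

\begin{lemma}\label{noinv}
$\Gamma$ preserves no probability measure on the projective tangent bundle
$\mathbb PTS$, and every nonzero tangent vector has an unbounded orbit.
\end{lemma}

\begin{proof}
Let $v\ne0$ be tangent at a point of $S^*$. Then $dx_j(v)\ne0$ for some $j$, so
the point is not on an extreme level of $\sigma_j$. By Theorem A (ii),
$\|DT_j^nv\|\to\infty$ while $dx_j(DT_j^nv)$ is constant. In particular $[v]$ is
not recurrent under $T_j$. By Poincar\'e recurrence, an invariant measure has no
mass over $S^*$.

At a node, $\mathbb PT_xS$ is the conic $Q=0$, which bounds the hyperbolic plane
$\{Q<0\}/\RR^*$. The derivative of $\iota_j$ on $\RR^3$ is the $Q$-reflection in
the $j$th coordinate vector. A line invariant under the three reflections would
either be orthogonal to all coordinate vectors, or be a coordinate axis
orthogonal to the other two. The first is impossible as $Q$ is nondegenerate, and
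the second would make $Q$ semidefinite. So $\Gamma$ acts as a non-elementary
group of isometries. It contains two hyperbolic elements without a common fixed
point, and both assertions follow.
\end{proof}

\subsection{Two positive harmonic functions}

For $(\tau,x)\in\HH\times S$, let $Z_\tau(x)$ be the class of the parabolic
bundle underlying the corresponding local system. The moduli spaces of semistable
parabolic bundles form a $\mathbb{CP}^1$-bundle over the $t$-line; see \cite{LSS}
for an explicit description. We trivialize it over $\HH$ by sending three chosen
points of $S$ to $0,1,\infty$. The Mehta--Seshadri theorem takes the following
form.

\medskip\noindent\textbf{Theorem B.} \cite{MS,Biquard} {\itshape Each
$Z_\tau:S\to\mathbb{CP}^1$ is a homeomorphism, and a diffeomorphism on $S^*$. The
map $(\tau,x)\mapsto Z_\tau(x)$ extends holomorphically to a neighborhood of
$\HH\times S$ in $\HH\times X$. For $\gamma\in\Gamma$, the map
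$Z_{\gamma\tau}\circ\gamma\circ Z_\tau^{-1}$ is a M\"obius transformation.}
\medskip

The second assertion holds because the parabolic bundle depends holomorphically
on $\tau$ and on the complex representation, semistability is open, and invariant
holomorphic maps descend to $X$. The third holds because $(\tau,x)$ and
$(\gamma\tau,\gamma x)$ give the same bundle. We choose the sign of $\Omega$ so
that $Z_\tau$ preserves orientation.

\begin{lemma}\label{qc}
$Z_\tau$ is quasiconformal.
\end{lemma}

\begin{proof}
Only the nodes need attention. In a chart centered at a node, normalize
$Z_\tau(0)=0$ and write $Z_\tau(w)=P_\tau(w)+O(|w|^{k+1})$. Here $P_\tau$ is
homogeneous of degree $k$, holomorphic in $\tau$, and nonzero for some $\tau$. By
Theorem B, $P_{\gamma\tau}\circ D\gamma$ is a nonzero multiple of $P_\tau$.

Let $w\in\RR^2\setminus\{0\}$. By Hurwitz's theorem, applied to
$\epsilon^{-k}Z_\tau(\epsilon w)$, the function $\tau\mapsto P_\tau(w)$ vanishes
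identically or nowhere. The directions of the first kind form a finite invariant
set, which is empty by Lemma \ref{noinv}. Hence $P_\tau$ has the same winding
number as $Z_\tau$, namely $2$.

Next let $w^\perp$ be $w$ rotated by $\pi/2$, and consider
\[
\tau\longmapsto\frac{dP_\tau(w)w^\perp}{kP_\tau(w)}
=\lim_{\epsilon\to0}\frac{dZ_\tau(\epsilon w)w^\perp}{dZ_\tau(\epsilon w)w}.
\]
This function is a real constant or takes values in $\HH$. The directions of the
first kind are those in which $dP_\tau$ is singular for all $\tau$, so they form
an invariant algebraic set. This set is not the whole circle, since $\arg P_\tau$
is not constant. So it is finite, and therefore empty. Thus $dP_\tau(w)$ is
invertible for $w\ne0$, and $dZ_\tau=dP_\tau+O(|w|^k)$ has bounded dilatation.
\end{proof}

Let $\|\cdot\|_\tau$ be the metric on $S^*$ with area form $\Omega$ for which
$Z_\tau$ is conformal. For $0\ne v\in T_xS^*$, choose $v'$ with $\Omega(v,v')=1$.
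Then
\[
h_v(\tau):=\|v\|_\tau^{-2}=\im\frac{dZ_\tau(v')}{dZ_\tau(v)}
\]
is a positive harmonic function on $\HH$. Theorem B, Lemma \ref{qc} and Harnack's
inequality give
\begin{equation}\label{hv}
h_{D\gamma v}(\gamma\tau)=h_v(\tau),\qquad
c\,e^{-d_\HH(i,\tau)}\le\|v\|^2h_v(\tau)\le Ce^{d_\HH(i,\tau)},
\end{equation}
where $d_\HH$ is the hyperbolic distance.

Let $\mathrm D_\tau(\varphi)$ be the Dirichlet integral for $\|\cdot\|_\tau$. For
a real $\psi\in L^\infty(S)$ of mean zero, define the logarithmic energy
\[
\mathcal E_\psi(\tau)=\frac{-1}{2\pi}\iint\log|Z_\tau(x)-Z_\tau(y)|\,
\psi(x)\psi(y)\,d\mu(x)\,d\mu(y).
\]
The kernel is the logarithm of the modulus of a meromorphic function. So it is
integrable on $S\times S$ and locally integrable on $\HH\times S\times S$. Since
each $Z_\tau$ is injective, the kernel is harmonic in $\tau$ for almost every
$(x,y)$. Hence \emph{$\mathcal E_\psi$ is harmonic}. It is nonnegative, because
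the duality between energy and Dirichlet integral on the sphere gives
\begin{equation}\label{dual}
\mathcal E_\psi(\tau)=\sup\Big\{\Big(\int\varphi\psi\,d\mu\Big)^2:\
\varphi\in C^\infty(S),\ \mathrm D_\tau(\varphi)\le1\Big\}.
\end{equation}

\section{Equidistribution of unitary solutions}

In this section, we prove Theorem \ref{T1}. A \emph{test function} is a smooth
function $\Phi:\cX\to[-1,1]$ which is constant outside a compact set and has
$\int\Phi\,dm=0$. Put
\[
A_s\Phi(g,x)=\int_0^1\Phi(gu_ra_s,x)\,dr .
\]
We must show that $A_s\Phi(g,x)\to0$. Below, $K$ is a compact subset of $G$.
Constants may depend on $\Phi$ and $K$, but the exponents $c_1,c_2,c_3$ do not.

Let $H(\tau)=\max\{\im\gamma\tau:\gamma\in SL(2,\ZZ)\}$. Then $\log H$ is
$1$-Lipschitz, $H$ is harmonic where $H>1$, and $H\asymp e^{d_\HH(i,\cdot)}$ on
$\cF$. The set
\[
K_Y=\{g\in G:\ gi\in\overline\cF,\ H(gi)\le Y\}
\]
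is compact. Recall that $\|\gamma\|^2=2\cosh d_\HH(i,\gamma i)$. We use three
standard facts, valid for $s,s'\ge0$:
\begin{gather}
|\{r\in[-2,1]:H(gu_ra_si)>Y\}|\le CY^{-1/2}\quad\text{for }g\in K,\label{nondiv}\\
|A_{s+s'}\Phi-A_sA_{s'}\Phi|\le2e^{-s},\label{semi}\\
\sup_{s,g,x}|A_s\Phi(gh,x)-A_s\Phi(g,x)|\to0\quad\text{as }h\to1.\label{equic}
\end{gather}
The first is quantitative non-divergence \cite{KM}. The second follows from
$a_su_r=u_{re^{-s}}a_s$. For the third, write $hu_r=u_{r'}b$ with $b$ lower
triangular. Then $r\mapsto r'$ is $C^1$-close to the identity, and $a_{-s}ba_s$
stays close to $1$.

\subsection{A large sieve inequality}

\begin{lemma}\label{mixing}
There is $c_1\in(0,1)$ such that for $g\in K$, $s\ge0$ and $\psi\in L^2(S)$,
\[
\Big|\int_SA_s\Phi(g,y)\psi(y)\,d\mu(y)\Big|\le Ce^{-2c_1s}\|\psi\|_{L^2}.
\]
\end{lemma}

\begin{proof}
First, $\Gamma$ has no almost invariant vectors in the space $L^2_0(S)$ of
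functions of mean zero. Suppose that $f_n$ are such unit vectors. They tend
weakly to zero by ergodicity. So a subsequence has a microlocal defect measure
\cite{Gerard}, which is a probability measure on the cosphere bundle of $S$. This
measure is natural under area preserving diffeomorphisms, and is unchanged by
perturbations of $f_n$ that tend to zero in norm. Hence it is $\Gamma$-invariant.
As $\Omega$ identifies $T^*S$ with $TS$, this contradicts Lemma \ref{noinv}.

Next, $L^2_0(\cX)$ is the sum of $L^2_0(\Gamma\backslash G)$, which has a
spectral gap, and of the space of equivariant maps $F:G\to L^2_0(S)$. Suppose
that the latter contains almost invariant unit vectors $F_n$. The functions
$g\mapsto\|F_n(g)\|$ are almost invariant, so they tend to $1$ in
$L^2(\Gamma\backslash G)$. Almost invariance also gives $f_n\in L^2_0(S)$ with
$F_n-f_n\to0$ in $L^2_{\rm loc}(G)$. Then $\|f_n\|\to1$, and equivariance gives
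$\|\gamma f_n-f_n\|\to0$, which is impossible.

Thus $L^2_0(\cX)$ has a spectral gap. Its matrix coefficients therefore decay
exponentially along $a_s$, with constants given by Sobolev norms that involve
only derivatives along $G$ \cite{Ratner2}. Let $\chi$ be a smooth probability
density on $G$, obtained by thickening $\{gu_r:0\le r\le1\}$ by $\epsilon$ in the
lower triangular directions and smoothing at scale $\epsilon$. The sum of the
$\Gamma$-translates of $\chi\otimes\psi$ has Sobolev norm at most
$C\epsilon^{-C}\|\psi\|_{L^2}$. Its pairing with $\Phi(\cdot\,a_s)$ equals the
required integral up to $O(\epsilon\|\psi\|_{L^2})$, as in \eqref{equic}. Take
$\epsilon=e^{-cs}$ with $c$ small.
\end{proof}

\begin{lemma}\label{sieve}
Let $g\in K$ and $s\ge1$. If $y_1,\dots,y_N\in S$ are $e^{-c_1s}$-separated, then
\[
\Big|\frac1N\sum_{j=1}^NA_s\Phi(g,y_j)\Big|\le C\Big(\sqrt{\frac sN}+e^{-c_1s}\Big).
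\]
\end{lemma}

\begin{proof}
Put $\rho=\frac13e^{-c_1s}$ and $\rho'=\frac13e^{-2s}$. Let $\psi$ and $\psi'$ be
the means over $j$ of the uniform probability densities on the balls
$B(y_j,\rho)$ and $B(y_j,\rho')$ respectively.

If $\Phi(gu_ra_s,\cdot)$ is not constant, then $\gamma gu_ra_s$ lies in a fixed
compact set for some $\gamma$ with $\|\gamma\|^2\le Ce^s$. By Lemma \ref{bounds},
$A_s\Phi(g,\cdot)$ is $Ce^s$-Lipschitz. So the mean to be estimated is
$\int A_s\Phi(g,\cdot)\psi'd\mu+O(e^{-s})$. Since $\|\psi\|_{L^2}\le C/\rho$,
Lemma \ref{mixing} gives $\int A_s\Phi(g,\cdot)\psi\,d\mu=O(e^{-c_1s})$. It
remains to treat $\psi'-\psi$.

Sum the $L^1$ Poincar\'e inequality over concentric dyadic balls. It shows that
the means of a function $\varphi$ over $B(y,\rho')$ and $B(y,\rho)$ differ by at
most
\[
C\int_{B(y,\rho)}\frac{|\nabla\varphi|\,d\mu}{\rho'+d(\cdot,y)}
\le C\sqrt s\,\|\nabla\varphi\|_{L^2(B(y,\rho))}.
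\]
The balls $B(y_j,\rho)$ are disjoint. Hence the Cauchy--Schwarz inequality,
\eqref{hv} and \eqref{dual} give $\mathcal E_{\psi'-\psi}(gi)\le Cs/N$.

The function $h\mapsto\mathrm D_{hi}(\Phi(h,\cdot))$ is $\Gamma$-invariant and
has compact support in $\Gamma\backslash G$, so it is bounded. By \eqref{dual},
\[
\Big(\int A_s\Phi(g,\cdot)(\psi'-\psi)\,d\mu\Big)^2
\le C\int_0^1\mathcal E_{\psi'-\psi}\big(g(r+ie^{-s})\big)dr
\le C\mathcal E_{\psi'-\psi}(gi).
\]
The last inequality holds for every nonnegative harmonic function, by the Poisson
representation. This completes the proof.
\end{proof}

\subsection{Separation of nearby solutions}

\begin{lemma}\label{linear}
There are $\eta\in(0,\frac14)$ and $c_2\in(0,1)$ such that $W_v=h_v^{1/4}H^\eta$
satisfies
\[
\int_0^1W_v(gu_ra_si)\,dr\le Ce^{-c_2s}W_v(gi)
\]
for all $g\in G$, $s\ge0$ and $0\ne v\in TS^*$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ denote the mean over hyperbolic discs of radius $1$. For a
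positive harmonic function $h$, Jensen's inequality gives
$\mathcal Mh^{1/2}\le h^{1/2}$, and equality at one point forces $h$ to be
constant. We claim that
\begin{equation}\label{strict}
\mathcal Mh_v^{1/2}\le(1-c)h_v^{1/2}\quad\text{on }\{H\le e\},
\end{equation}
with $c$ independent of $v$. If not, \eqref{hv} and compactness give unit vectors
$v_n\to v\in TS$ for which $h_{v_n}$ tends to a positive constant. But
$\|D\gamma\,v_n\|^{-2}\asymp h_{v_n}(\gamma^{-1}i)$. So $v$ has a bounded orbit,
contrary to Lemma \ref{noinv}.

We have $\mathcal MW_v\le(\mathcal Mh_v^{1/2})^{1/2}(\mathcal MH^{2\eta})^{1/2}$.
On $\{H\le e\}$ this is at most $(1-c)^{1/2}e^\eta W_v$. On $\{H>e\}$ the ratio
$\mathcal MH^{2\eta}/H^{2\eta}$ is a constant less than $1$, again by Jensen's
inequality. So for small $\eta$ we get $\mathcal MW_v\le e^{-c_2}W_v$ on $\HH$.

Run the random walk with operator $\mathcal M$ from $gi$ until it leaves the disc
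of radius $s$ about $gi$. This takes at least $s$ steps. By optional stopping,
the expected value of $W_v$ at the exit is at most $e^{-c_2s}W_v(gi)$. The exit
law is rotation invariant and $\log W_v$ is $1$-Lipschitz. So the mean of $W_v$
on the circle of radius $s$ is at most $Ce^{-c_2s}W_v(gi)$. Finally, $r+ie^{-s}$
is within bounded distance of the point at distance $s$ on the ray from $i$ to
$r$, and $dr$ is comparable to the visual measure on $[0,1]$.
\end{proof}

Put $\delta(g,x,y)=d(\gamma x,\gamma y)$, where $\gamma\in\Gamma$ is determined
by $\gamma gi\in\cF$.

\begin{lemma}\label{pairs}
There is $c_3>0$ with the following property. Let $g\in K$, $x\in S^*$, $y\ne x$
and $s\ge C(1+|\log d(x,y)|)$. Then for all $L>0$,
\[
|\{r\in[0,1]:\delta(gu_ra_s,x,y)\le e^{-L}\}|\le Ce^{-c_3L}.
\]
The constants do not depend on $x$ and $y$.
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Put $R=L/20$ and $\varepsilon=c_2/2$.

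\textbf{Step 1.} Let $h\in G$, $x'\in S^*$ and $y'\in S$ satisfy
$H(hi)\le e^{\varepsilon R}$ and $\delta(h,x',y')>e^{-L-\varepsilon R}$. We show
that the set of $r\in[0,1]$ with
\begin{equation}\label{bad}
H(hu_ra_Ri)\le e^{\varepsilon R},\qquad\delta(hu_ra_R,x',y')\le e^{-L}
\end{equation}
has measure at most $Ce^{-\varepsilon R}$.

We may assume $hi\in\cF$. Let $r$ satisfy \eqref{bad}, put $\tau=hu_ra_Ri$, and
let $\gamma\tau\in\cF$. Then $\|\gamma\|\le Ce^R$, so
$d(x',y')\le Ce^{2R-L}\le c\|\gamma\|^{-8}$. By Lemma \ref{bounds} (ii), one of
two unit vectors $v$, which do not depend on $r$, has
$\|D\gamma\,v\|\le Ce^{\varepsilon R}$. Now \eqref{hv} gives
\[
W_v(\tau)\ge c\,e^{-(3/4-\eta)\varepsilon R},\qquad
W_v(hi)\le Ce^{(1/4+\eta)\varepsilon R}.
\]
So $W_v(\tau)\ge ce^{-\varepsilon R}W_v(hi)$. The assertion follows from Lemma
\ref{linear} and Chebyshev's inequality.

\textbf{Step 2.} Let $I_s=[-2e^{-s},1]$, and let $q_s(L)$ be the measure of the
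set of $r\in I_s$ with $\delta(gu_ra_s,x,y)\le e^{-L}$. For $s\ge R$ and any
$F\ge0$, a change of variables gives
\[
\int_{I_s}F(gu_ra_s)\,dr\le\int_{I_{s-R}}\int_0^1F(gu_ra_{s-R}u_{r'}a_R)\,dr'\,dr .
\]
Using Step 1, and \eqref{nondiv} at the times $s$ and $s-R$, we obtain
\[
q_s(L)\le q_{s-R}(L+\varepsilon R)+Ce^{-\varepsilon R/2}.
\]
Iterate this until a pair $(s_*,L_*)$ with $s_*<L_*/20$ is reached. The values of
$L$ grow geometrically, so the errors add up to at most $Ce^{-c_3L}$. The
quantity $L+\varepsilon s$ is conserved, so $L_*\ge\varepsilon s/2$. At time
$s_*$, the element $\gamma$ in the definition of $\delta$ has
$\|\gamma\|\le Ce^{s_*}$. By Lemma \ref{bounds} (i) and the hypothesis on $s$,
\[
\delta(gu_ra_{s_*},x,y)\ge c\,e^{-L_*/10}d(x,y)>e^{-L_*}.
\]
Hence $q_{s_*}(L_*)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

The point of the next lemma is that $N$ does not depend on $\rho$.

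\begin{lemma}\label{few}
Given $\Phi$, $K$ and $\epsilon>0$, there is $N$ with the following property. For
every $\rho>0$ and all sufficiently large $s$, the set
\[
\{y\in S^*:\ \sup_{g\in K}|A_s\Phi(g,y)|>\epsilon\}
\]
does not contain $N$ points that are $\rho$-separated.
\end{lemma}

\begin{proof}
By \eqref{equic} we may replace $K$ by a finite set and $\epsilon$ by
$\epsilon/2$. By the pigeonhole principle, it is enough to fix $g$ and to find
$N$ such that $|\frac1N\sum_jA_s\Phi(g,y_j)|<\epsilon/2$ for all $\rho$-separated
$y_1,\dots,y_N\in S^*$ and all large $s$.

Choose $Y$ so that the right side of \eqref{nondiv} is at most $\epsilon/4$. Put
$s'=\sqrt N$, and write $gu_ra_{s-s'}=\gamma_r^{-1}h_r$ with $h_ri\in\cF$. Let
$s$ be large in terms of $\rho$ and $N$. By Lemma \ref{pairs}, the points
$\gamma_ry_j$ are $e^{-c_1s'}$-separated for $r$ outside a set of measure
$CN^2e^{-c_1c_3s'}$. Apply \eqref{semi}, and then Lemma \ref{sieve} on $K_Y$:
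\[
\Big|\frac1N\sum_jA_s\Phi(g,y_j)\Big|\le2e^{s'-s}+\frac\epsilon4
+CN^2e^{-c_1c_3\sqrt N}+C_Y\big(N^{-1/4}+e^{-c_1\sqrt N}\big).
\]
Choose first $N$ and then $s$ large.
\end{proof}

We can now prove \eqref{equi} in a uniform form.

\begin{theorem}\label{uniform}
Suppose that $g_n\to g$, $x_n\to x$ and $s_n\to\infty$, where $\Gamma x$ is
infinite. Then $A_{s_n}\Phi(g_n,x_n)\to0$ for every test function $\Phi$.
\end{theorem}

\begin{proof}
By \eqref{equic} we may take $g_n=g$. Suppose that
$|A_{s_n}\Phi(g,x_n)|>4\epsilon$ for all $n$. Choose $Y\ge2$ so that the right
side of \eqref{nondiv} is at most $\epsilon$. Let $N$ be given by Lemma \ref{few}
for $\Phi$, $K_Y$ and $\epsilon$.

Fix $R$ with $2e^{-R}<\epsilon$, and write $gu_ra_R=\gamma_r^{-1}h_r$ with
$h_ri\in\cF$. Only finitely many $\gamma_r$ occur. By \eqref{semi}, the set
\[
E_n=\{r\in[0,1]:\ h_r\in K_Y,\ |A_{s_n-R}\Phi(h_r,\gamma_rx_n)|>\epsilon\}
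\]
has measure at least $\epsilon$. There is $\rho>0$ such that, for large $n$,
$\gamma_rx\ne\gamma_{r'}x$ implies $d(\gamma_rx_n,\gamma_{r'}x_n)>\rho$. By Lemma
\ref{few}, $\gamma_rx$ takes fewer than $N$ values on $E_n$ when $n$ is large.
Let $\Lambda$ be the stabilizer of $x$. We conclude that for every large $R$
there is $\gamma\in\Gamma$ with
\begin{equation}\label{conc}
|\{r\in[0,1]:\ gu_ra_R\in\Lambda\gamma K_Y\}|\ge\epsilon/N .
\end{equation}

Let $\pi$ be the representation of $G$ on $L^2(\Lambda\backslash G)$. It has no
invariant vector, since $\Lambda$ has infinite index in $\Gamma$. Consider the
set of all $gu_rb$, with $r\in[0,1]$ and $b$ in a small neighborhood of $1$ in
the lower triangular group. Let $F$ be the sum of the $\Lambda$-translates of its
indicator function. By \eqref{conc}, $\pi(a_{-R})F$ has integral at least $c$
over $\Lambda\gamma K'$, where $c$ and the compact set $K'\supset K_Y$ do not
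depend on $R$.

Let $\chi$ be the indicator function of $K'^{-1}K'$. Then
$\pi(\chi)\pi(a_{-R})F\ge c$ on $\Lambda\gamma K'$. The measure of this set is at
least that of its image in $\Gamma\backslash G$. Hence
\[
c'\le\|\pi(\chi)\pi(a_{-R})F\|^2
=\iint\chi(h)\chi(h')\langle\pi(a_Rh'^{-1}ha_{-R})F,F\rangle\,dh\,dh'
\]
with $c'>0$ independent of $R$. But $a_Rha_{-R}\to\infty$ for almost every $h$.
By the Howe--Moore theorem the right side tends to zero, a contradiction.
\end{proof}

The next statement, for discs and $\tau_0=i$, completes the proof of Theorem
\ref{T1}.

\begin{corollary}\label{count}
Let $B_R$ be the disc $\{d_\HH(i,\tau)\le R\}$ or the box $I\times[e^{-R},1]$,
and let $|B_R|$ be its hyperbolic area. Let $\Gamma x$ be infinite and
$\tau_0\in\HH$. If $\varphi$ is bounded on $S$ and continuous $\mu$-almost
everywhere, then
\[
\lim_{R\to\infty}\frac{2\pi}{|B_R|}\sum_{\gamma^{-1}\tau_0\in B_R}\varphi(\gamma x)
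=\int\varphi\,d\mu .
\]
\end{corollary}

\begin{proof}
We may assume that $\varphi$ is continuous and nonnegative. Let $\chi$ be a
continuous probability density supported within distance $\epsilon$ of $\tau_0$,
and put $\Psi(\tau)=\sum_\gamma\chi(\gamma\tau)\varphi(\gamma x)$. By
\eqref{equi}, the means of $\Psi$ over $I+ie^{-s}$ tend to
$\frac1{2\pi}\int\varphi\,d\mu$. The same holds for large circles. Indeed, a
small rotation has the form $u_rb$ with $b$ lower triangular and close to $1$, so
a circle can be cut into a fixed number of arcs, each uniformly close to a
horocycle arc.

Integrating, we get the same limit for the means over $B_R$. Up to an error
$o(e^R)$, the sum in the statement lies between the integrals of $\Psi$ over
$B_{R-\epsilon}$ and $B_{R+\epsilon}$. Now let $\epsilon\to0$.
\end{proof}

\section{Invariant measures of the horocycle flow}

In this section, we prove Theorem \ref{T2}. We shall see that a measure outside
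the list forces the action near some finite orbit to have the same linearization
as in Hitchin's case. The following lemma excludes this.

\begin{lemma}\label{cayley}
Let $x\in S$ have a stabilizer $\Lambda$ of finite index in $\Gamma$. Suppose
that there is an isomorphism $L:\RR^2\to T_xS$ with
$D\gamma(x)=\pm L\gamma L^{-1}$ for all $\gamma\in\Lambda$. Then $X$ is the
Cayley cubic.
\end{lemma}

\begin{proof}
For each $\alpha$ there is $q\ge1$ such that $DT_\alpha^q(x)=LT_\alpha^qL^{-1}$.
This map has unbounded powers.

Suppose first that $x$ is a node. The derivative of $T_j$ on $\RR^3$ preserves
$Q$ and the plane $v_j=0$. If $|x_j|<2$, then $Q$ is definite on this plane and
the powers are bounded. Hence $x_j=\pm2$ for all $j$. As $Q$ is nondegenerate,
$x_1x_2x_3=-8$. Now $\partial_jf(x)=0$ gives $b_j=0$, and $f(x)=0$ gives $b_0=4$.

Let $x\in S^*$. We claim that there is $c\ne0$ such that at $x$, for all
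$\alpha$,
\begin{equation}\label{dx}
dx_\alpha(Lw)=c\,y_\alpha\det(\alpha,w),\qquad\text{where }
y_\alpha^2=1-x_\alpha^2/4 .
\end{equation}
If $dx_\alpha\ne0$, Theorem A (ii) gives
$|\Omega(v,DT_\alpha^qv)|=q\,d\sigma_\alpha(v)^2$. Comparing with
$|\det(w,T_\alpha^qw)|=2q\det(\alpha,w)^2$, we obtain \eqref{dx}. If
$dx_\alpha=0$, use the coordinates $(x_\alpha,x_\beta,x_{\alpha+\beta})$ with
$\det(\alpha,\beta)=1$. The tangent plane is then a level plane of $x_\alpha$. On
it $T_\alpha$ is affine, and its linear part preserves
$v_2^2+v_3^2+x_\alpha v_2v_3$. So $x_\alpha=\pm2$, and \eqref{dx} holds with
$y_\alpha=0$.

Put $\zeta_\alpha=-x_\alpha/2+iy_\alpha$. Then $|\zeta_\alpha|=1$ and
$\zeta_{-\alpha}=\bar\zeta_\alpha$. Differentiating \eqref{edge} in the direction
$L(\alpha-\beta)$ gives
\[
2y_{\alpha+\beta}+x_\beta y_\alpha+x_\alpha y_\beta=0,\qquad\text{that is,}\qquad
\im\zeta_{\alpha+\beta}=\im(\zeta_\alpha\zeta_\beta).
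\]
Let $\zeta_1,\zeta_2,\zeta_3$ belong to $\alpha,\beta,-\alpha-\beta$, and let
$\Pi$ be their product. Then $\im(\Pi\bar\zeta_j)=\im\bar\zeta_j$ for each $j$.
So either $\Pi=1$, or $\Pi=-\zeta_j^2$ for all $j$. In the second case
$\Pi^2=-\Pi^3$, so all $\zeta_j=\pm1$. Then the differentials of all three
coordinates vanish on $T_xS$, which is impossible.

Hence $\zeta_{\alpha\pm\beta}=\zeta_\alpha\zeta_\beta^{\pm1}$. Substituting
$x_\alpha=-2\re\zeta_\alpha$ into \eqref{edge} gives $b_1=b_2=b_3=0$. Then
$f(x)=0$ gives $b_0=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Dani's theorem \cite{Dani}, the projection of $\nu$ to $\Gamma\backslash G$ is
Haar measure or is carried by a closed horocycle. In the second case $\nu$ is the
suspension of an ergodic measure of some $T_\alpha$, and Theorem A (ii) gives
(iii). So assume that the projection is Haar measure.

Let $F$ be the union of the finite orbits. It is finite by Theorem A (iv), and it
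contains the nodes. Put $\cL=\Gamma\backslash(G\times F)$. If $\nu(\cL)=1$, then
Dani's theorem gives (ii). Assume that $\nu(\cL)=0$ and $\nu\ne m$, and choose a
test function with $\int\Phi\,d\nu=4\epsilon>0$. We reach a contradiction in
three steps.

For $g\in G$ and $n\in\mathbb N$, define $\gamma_n$ by $\gamma_nga_{-n}i\in\cF$.
For almost every $g$, the ergodic theorem shows that $\log H(ga_{-n}i)=o(n)$, and
that the times $n$ with $\gamma_nga_{-n}\in K_2$ have gaps $o(n)$. We call them
return times.

\textbf{Step 1.} For $\nu$-almost every $(g,x)$ there is $x_0\in F$ such that
\begin{equation}\label{close}
d(\gamma_nx,\gamma_nx_0)\le e^{-cn}\quad\text{for all large }n.
\end{equation}

Let $h\in K_2$, $y\notin F$ and $s\ge C(1+|\log d(y,F)|)$, where we put
$d(y,\emptyset)=1$. By \eqref{nondiv} and Lemma \ref{pairs}, the point
$(hu_ra_s,y)$ lies in a fixed compact subset of $\cX\setminus\cL$ for $r$ outside
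a set of measure $\epsilon$. By Theorem \ref{uniform}, there is $s'$ with
$|A_{s'}\Phi|\le\epsilon$ on this compact set. So \eqref{semi} gives a constant
$C_1$ such that
\begin{equation}\label{far}
|A_s\Phi(h,y)|\le3\epsilon\quad\text{whenever }s\ge C_1(1+|\log d(y,F)|).
\end{equation}
On the other hand, the ergodic theorem for $\nu$ gives
\[
A_n\Phi(ga_{-n},x)=e^{-n}\int_0^{e^n}\Phi(gu_r,x)\,dr\to4\epsilon .
\]
Comparing with \eqref{far}, we see that $F\ne\emptyset$ and that
$d(\gamma_nx,F)\le Ce^{-n/C_1}$ at all large return times $n$. For $k$ between
$n$ and the next return time, $\gamma_k\gamma_n^{-1}$ is $e^{o(n)}$-Lipschitz by
Lemma \ref{bounds}. Since $F$ is finite and invariant, \eqref{close} follows.

\textbf{Step 2.} We linearize $\nu$ along $\cL$.

Let $w_n\ne0$ represent $\gamma_nx$ in a fixed chart centered at $\gamma_nx_0$,
and let $B_n$ be the derivative of $\gamma_{n+1}\gamma_n^{-1}$ at $\gamma_nx_0$.
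At a node we choose the signs consistently. Lemma \ref{bounds} gives
\begin{equation}\label{rec}
w_{n+1}=B_nw_n+O(e^{o(n)}|w_n|^2).
\end{equation}
The cocycle $(B_n)$ over $\cL$ preserves area, and it is log-integrable because
$\log H$ is integrable. Let $\pm\chi$ be its Lyapunov exponents. By Oseledets'
theorem, for almost every $g$,
\[
\|(B_k\cdots B_n)^{\pm1}\|\le e^{\chi(k-n)+o(k)}\qquad(k\ge n).
\]
By \eqref{close}, we may regard \eqref{rec} as a linear recursion whose matrices
differ from $B_n$ by exponentially small terms. Such a perturbation does not
change the exponents \cite[Theorem 4.1]{Ruelle}. Therefore $\chi>0$ and
$|w_n|=e^{-\chi n+o(n)}$. Summing the errors in \eqref{rec}, we find that
\[
v=\lim_{n\to\infty}D\gamma_n(x_0)^{-1}w_n\in T_{x_0}S
\]
exists and that $|D\gamma_nv-w_n|\le e^{-2\chi n+o(n)}$. In particular $v\ne0$,
and $v$ spans the contracted Oseledets line $E(g,x_0)$.

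If $g$ is replaced by $gu_ra_s$, then $\gamma_n$ is multiplied on the left by an
element of norm $e^{o(n)}$. By Lemma \ref{bounds}, this changes neither
$E(g,x_0)$ nor $\pm v$. Hence the map $(g,x)\mapsto(g,x_0,\pm v)$ commutes with
the horocycle flow, as well as with $\Gamma$. By Dani's theorem, the image of
$\nu$ in $\cL$ is the Haar measure of one component $\Lambda\backslash G$, where
$\Lambda$ is the stabilizer of a point $x_0\in F$.

Let $\pm V(g)\in E(g,x_0)$ be the vectors whose length is the smallest median of
the conditional law of $\|v\|$ given $g$. Then $V\ne0$, and almost everywhere
\[
V(\gamma gu_r)=\pm D\gamma(x_0)V(g),\qquad\gamma\in\Lambda .
\]

\textbf{Step 3.} We show that $V$ is linear, by a cross-ratio argument of the
kind used in proofs of Mostow rigidity.

The ratio $\|V(ga_s)\|/\|V(g)\|$ is a horocycle invariant function on
$\Lambda\backslash G$, so it depends only on $s$. It is a measurable character of
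$\RR$. Thus $V$ is a function of $w=\pm g\binom10\in\RR^2$, homogeneous of some
degree $\beta$. Since $\Lambda$ acts ergodically on
$\mathbb{RP}^1\times\mathbb{RP}^1$, there is $c\ge0$ with
\begin{equation}\label{det}
|\Omega(V(w),V(w'))|=c\,|\det(w,w')|^\beta\quad\text{almost everywhere}.
\end{equation}
If $c=0$, then $\Lambda$ fixes a line in $T_{x_0}S$, contrary to Lemma
\ref{noinv}. So $c>0$.

Apply Pl\"ucker's identity to four vectors and to their images under $V$. It
shows that for almost every $z\in(0,1)$, one of the numbers $z^\beta$,
$(1-z)^\beta$, $1$ is the sum of the other two. By analyticity one of these three
relations holds identically, and $z=\frac12$ gives $\beta=1$.

Now square \eqref{det} for three generic values of $w'$. This shows that
$V(w)\otimes V(w)$ is an invertible linear function of $w\otimes w$. That linear
map preserves the cone of squares, so $V(w)=\pm Lw$ for an isomorphism $L$. Hence
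$D\gamma(x_0)=\pm L\gamma L^{-1}$ on $\Lambda$. By Lemma \ref{cayley} and Theorem
A (iv), all $n_k$ are integers, a contradiction.
\end{proof}

\section{Poles and the mean field equation}

In this section, we prove Theorem \ref{T3} and Corollary \ref{C1}. Fix
$\vartheta=\theta^\pm$. For an irreducible $x\in X$, let $\cD_x$ be the set of
$\tau\in\HH$ for which $x$ is the monodromy of a Heun equation with exponents
\begin{equation}\label{heun}
\pm\vartheta_k/2\ \text{ at }t_k\ (k=1,2,3),\qquad1\pm\vartheta_0/2\ \text{ at }\infty .
\end{equation}
Then $\cD_{\gamma x}=\gamma\cD_x$. We first recall the collapse theorem.

\medskip\noindent\textbf{Theorem C.} \cite[Lemma 3.1, Theorems 3.1 and 4.1]{CKL}
{\itshape As $\tau\to\tau_0\in P^\pm$, equation \eqref{scheme} converges to a
Heun equation with exponents \eqref{heun}. Every such Heun equation at $\tau_0$
arises in this way from some solution of \eqref{PVI}.}
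\medskip

The last sentence holds because the accessory parameter of the limit, computed in
\cite{CKL}, is a nonconstant affine function of the free coefficient in the
expansion of $p$ at $\tau_0$.

\begin{lemma}\label{poles}
If a solution of \eqref{PVI} has irreducible monodromy $x$, then $P^\pm=\cD_x$.
\end{lemma}

\begin{proof}
By Theorem C, it is enough to show that $x$ determines $\lambda$. Let $Y$ and
$\tilde Y$ be bases of solutions of two equations \eqref{scheme} with the same
$t$ and the same monodromy matrices. Then $\det(Y,\tilde Y)$ is entire in $\xi$
and is $O(\xi^{-1})$, so it vanishes. Thus the two equations have the same ratio
of solutions, and hence the same apparent singularity.
\end{proof}

We have $\tau\in\cD_x$ if and only if the following holds.
\begin{itemize}
\item[$(*)$] There is a multivalued holomorphic vector $Y(\xi)\ne0$ with
monodromy $x$ whose components, in an eigenbasis of each $M_k$, are holomorphic
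multiples of the powers \eqref{heun} of a local coordinate.
\end{itemize}
Indeed, $(*)$ forces $\det(Y,Y')=c/(\xi(\xi-1)(\xi-t))$, and $c\ne0$ by
irreducibility. Condition $(*)$ says that the logarithmic extension of the local
system with exponents $\pm\vartheta_k/2$, which has degree zero, is a nontrivial
bundle.

Off $\cD_x$, the local system is therefore given by a Schlesinger system with
residues $R_k$ at $t_k$, having eigenvalues $\pm\vartheta_k/2$. Consider the
$\Gamma$-invariant family of forms
\[
\varpi_x=\Big(\frac{\tr R_1R_3}{t}+\frac{\tr R_2R_3}{t-1}\Big)dt .
\]

\medskip\noindent\textbf{Theorem D.} \cite{Miwa,Malgrange,Jimbo,ILP} {\itshape
\begin{itemize}
\item[(i)] Locally on the irreducible part of $X$, we have
$\varpi_x=d_\tau\log\Theta(\tau,x)$ with $\Theta$ holomorphic. The zeros of
$\Theta(\cdot,x)$ are simple, and they are the points of $\cD_x$.
\item[(ii)] Let $t\to t_k$ in a sector, where $k\in\{0,1,2\}$. Let $q$ be a local
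coordinate at $t_k$, and let $\alpha$ be the pinched curve. Then
$\varpi_x=(\varrho_k+o(1))\,dq/q$, where
\[
4\varrho_0=\sigma_\alpha^2-\vartheta_0^2+\vartheta_3^2,\qquad
4\varrho_k=\sigma_\alpha^2-\vartheta_k^2-\vartheta_3^2\quad(k=1,2).
\]
This holds locally uniformly in $x\in S$ away from the extreme levels of
$\sigma_\alpha$.
\end{itemize}}
\medskip

We need two consequences. First, the local representation in (i) persists in the
chart $\CC^2$ at a node. Indeed, the zero divisor extends across
$\HH\times\{0\}$ by the Remmert--Stein theorem. If $\Theta_0$ is a reduced local
equation for it, then $\varpi-d_\tau\log\Theta_0$ extends holomorphically by
Hartogs' theorem. In a compact analytic family of sets, the number of connected
components is bounded. We apply this to $\{\Theta=0\}$ and $\{\re\Theta=0\}$. It
follows that, uniformly in $x\in S^*$, the set $\cD_x$ has boundedly many points
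in a given compact set, and $\im\int\varpi_x$ is bounded along a given compact
analytic arc whenever the arc avoids $\cD_x$.

Second, by (i) the points of $\cD_x$ are locally analytic functions of
$x\in S^*$. Eremenko \cite{Eremenko} proved that there are only finitely many
conformal metrics of curvature one on the sphere with four given cone points and
given angles that are not multiples of $2\pi$. So these functions have finite
fibers, and their Jacobians are nonzero almost everywhere. Hence a given null set
in $\HH$ misses $\cD_x$ for almost every $x$, and
\begin{equation}\label{nu}
\int\varphi\,d\nu^\pm=\int_S\ \sum_{\tau\in\cD_x\cap\cF}\varphi(t(\tau))\,d\mu(x)
\end{equation}
defines an absolutely continuous measure. Its support is the closure of
$\bigcup_{x\in S^*}t(\cD_x)$.

\begin{lemma}\label{bounded}
The function $\mathcal N(x)=\#(\cD_x\cap\cF)$ is bounded on $S^*$.
\end{lemma}

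\begin{proof}
Only the cusps remain to be considered. By symmetry it is enough to treat a
sector $0<|t|\le\frac18$, $|\arg t|\le C$. By compactness, we may restrict the
tuple $M=(M_k)$ to a small neighborhood of a given unitary tuple. Write the
monodromy around the pair $0,t$ as $e^{2\pi i\Sigma}$, where $\Sigma$ is
Hermitian, analytic in $M$, and has its spectrum in a fixed interval $(a,a+1)$.

Vector bundles on a disc are trivial, also with analytic parameters. So the
vectors on $|\xi|>\frac12$ which satisfy $(*)$ at $1$ and $\infty$ have the form
$\xi^\Sigma G_1(\xi)Y_1(\xi)$ near $|\xi|=\frac12$, where $Y_1$ is holomorphic on
$|\xi|>\frac12$ and vanishes at $\infty$. Likewise, with $\xi=t\zeta$, the
vectors on $|\zeta|<2$ which satisfy $(*)$ at $\xi=0,t$ have the form
$t^a\zeta^\Sigma G_2(\zeta)Y_2(\zeta)$ near $|\zeta|=2$, where $Y_2$ is
holomorphic on $|\zeta|<2$. The matrices $G_1,G_2$ are holomorphic and invertible
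near the two circles, analytic in $M$, and independent of $t$.

Let $y_n$ and $y_n'$ be the Laurent coefficients of $G_1Y_1$ and $G_2Y_2$. The
two vectors continue each other exactly when
\[
y_n'=t^nB_1y_n\quad(n\ge0),\qquad y_n=t^{-n-1}B_2y_n'\quad(n<0),
\]
where $B_1=t^{\Sigma-a}$ and $B_2=t^{a+1-\Sigma}$ have norm at most $1$. Regard
$M,t,B_1,B_2$ as independent variables, with $|t|<\frac14$. On the Hardy spaces
of $Y_1$ and $Y_2$, this system is a compact perturbation of a pair of Toeplitz
operators with invertible symbols. It is thus an analytic family of Fredholm
operators, and the set where its kernel is nonzero is analytic.

The map $(M,t)\mapsto(B_1,B_2)$ is bounded on our sector, and it is definable in
the o-minimal structure $\RR_{\rm an,exp}$ \cite{vdDM}. Hence the set of $(M,t)$
satisfying $(*)$ is definable. Its fibers over irreducible $M$ are discrete, so
they are finite and of bounded cardinality.
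\end{proof}

\begin{lemma}\label{mass}
$\int_S\mathcal N\,d\mu=\kappa(\vartheta)$.
\end{lemma}

\begin{proof}
Move one half-cusp of $\cF$ by an element of $\Gamma$, which does not change the
integral. Then the part $\{H>2\}$ consists of three half-strips, in which the
curves defining $\sigma_1,\sigma_2,\sigma_3$ are pinched. Let
$w_k(x,Y)=\frac1{2\pi}\im\int\varpi_x$, the integral being taken across the
half-strip at $t_k$ along $H=Y$, counterclockwise about $t_k$.

Apply the argument principle on the compact part $\{H\le2\}$ and integrate over
$S$. All boundary terms are bounded. Those from paired sides cancel, because
$\mu$ and $\varpi$ are invariant. So the compact part contributes
$-\sum_k\int w_k(x,2)\,d\mu$.

In the half-strip at $t_k$, we average instead over a level circle of the
corresponding $\sigma_j$. The twist preserves this circle and its measure, so the
sides cancel again. For almost every level, the mean number of points with
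$2<H<Y$ is the mean of $w_k(x,2)-w_k(x,Y)$. By Theorem D (ii), this tends to the
mean of $w_k(x,2)-\varrho_k$ as $Y\to\infty$. Integrating over the levels and
adding, we get
\[
\int\mathcal N\,d\mu=-\sum_{k=0}^2\int\varrho_k\,d\mu
=\frac14\Big(\sum_{k=0}^3\vartheta_k^2-\sum_{j=1}^3\int\sigma_j^2\,d\mu\Big).
\]
By Theorem A (ii), $\sigma_j$ is uniformly distributed on $J_j$. This gives
\eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The measure \eqref{nu} has mass $\kappa(\theta^\pm)$ by Lemma \ref{mass}. Let $x$
be the monodromy of the solution. By Lemma \ref{poles},
$\#(P^\pm\cap\gamma^{-1}\cF)=\mathcal N(\gamma x)$. By Theorem D, $\mathcal N$ is
locally constant at each $y$ which lies on no extreme level and has
$\cD_y\cap\partial\cF=\emptyset$. Almost every $y$ is of this kind. So (i)
follows from Lemmas \ref{bounded} and \ref{mass} and Corollary \ref{count}.

For (ii), fix a small $\epsilon>0$. By a partition of unity, we may assume that
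$\varphi\ge0$ is supported in $t(U)$, where $U$ is a disc with center $\tau_0$
and radius at most $\epsilon$ on which $t$ is injective. The function
\[
\tilde\varphi(y)=\sum_{\tau\in\cD_y\cap U}\varphi(t(\tau))
\]
is bounded and continuous on $S^*$, and
$\int\tilde\varphi\,d\mu=\int\varphi\,d\nu^\pm$. Let $B_R=I\times[e^{-R},1]$. Up
to an error $O(R)$, the sum in (ii) over $\im\tau\ge e^{-R}$ lies between the
sums of $\tilde\varphi(\gamma x)$ over $\gamma^{-1}\tau_0\in B_{R-\epsilon}$ and
over $\gamma^{-1}\tau_0\in B_{R+\epsilon}$. Since $|B_R|\sim|I|e^R$, Corollary
\ref{count} gives (ii) up to a factor $e^{\pm\epsilon}$. As $\epsilon$ is
arbitrary, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
By \eqref{kappa}, $\kappa(\theta^+)-\kappa(\theta^-)=\theta_0\ne0$. So one of
$\nu^\pm$ is nonzero, and by Theorem \ref{T3} (ii) the poles accumulate at every
real point.

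Equation \eqref{MFE} has an even solution exactly when $\mathbb{CP}^1$ carries a
conformal metric of curvature one with angles $2\pi\vartheta_k$ at $t_k$. This
means that some Heun equation with exponents \eqref{heun} has unitary monodromy.
Such monodromy is irreducible, by the argument of Section 1.2. So the set in
question is $\bigcup_{y\in S^*}t(\cD_y)$. It contains $t(P^\pm)$ and lies in the
support of $\nu^\pm$. By Theorem \ref{T3} (ii), $t(P^\pm)$ is dense in this
support.
\end{proof}

\end{document}
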